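# Sharp Interface Limits of Cahn–Hilliard Fluids Past a Collision: Non-Uniqueness and Arbitrary Break-Up Times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sharp interface limit of the Stokes/Cahn–Hilliard system, of model H and of the Cahn–Hilliard equation beyond the first singularity of the limit flow. We show that in general this limit does not exist. On the two-dimensional torus we construct a real analytic initial interface which bounds a thin layer whose two sides collide in finite time. Well-prepared solutions approximating this one interface have uncountably many different limits. In one of them the layer reopens and becomes flat. In others it remains in a singular state for as long as we wish and then breaks at a prescribed time. There is no external force. The proof combines estimates for the limit system that are uniform in the thickness of the layer with a relative energy inequality that stays valid through the collision.

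## 1 Introduction and Overview

Diffuse interface models for two-phase flows replace the interface by a layer of thickness $\epsilon>0$. Their main advantage is that they keep their meaning when drops merge or films break. It is therefore important to know whether the outcome of such an event is determined in the limit $\epsilon\to0$.

Known results on this limit are mainly of two kinds. The first kind gives convergence while the limit flow is smooth. For the Cahn–Hilliard equation this is due to Alikakos, Bates and Chen [6], and for a Stokes/Cahn–Hilliard system and short times to Abels and Marquardt [3, 4]. Dong [12] recently showed that for the Cahn–Hilliard equation it suffices that the data are *well prepared*, meaning that their phases and energies converge. Results of the second kind are global in time, but only give subsequences converging to varifold solutions; see Chen [9], Abels and Röger [5], and Abels and Lengeler [2]. The radial case is treated globally by Stoth [15].

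Fischer, Hensel, Laux and Simon [13] proved that varifold solutions of the Mullins–Sekerka flow with sharp energy dissipation are unique while a smooth solution exists. They note that symmetric singularities can cause non-uniqueness. To our knowledge it has remained open whether subsequences are really needed for smooth initial interfaces, that is, whether the diffuse model selects one continuation past a singularity. We show that it does not.

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\Omega=\mathbb T^2$, with points $(x,y)$, $|y|\le\pi$. We consider
$$\rho(\partial_t\mathbf v^\epsilon+\mathbf v^\epsilon\cdot\nabla\mathbf v^\epsilon)-\nu\Delta\mathbf v^\epsilon+\nabla p^\epsilon=\mu^\epsilon\nabla c^\epsilon,\qquad \operatorname{div}\mathbf v^\epsilon=0,\tag{1.1}$$
$$\partial_tc^\epsilon+\mathbf v^\epsilon\cdot\nabla c^\epsilon=\Delta\mu^\epsilon,\qquad \mu^\epsilon=-\epsilon\Delta c^\epsilon+\epsilon^{-1}f'(c^\epsilon).\tag{1.2}$$
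Here $\rho\ge0$ and $\nu\in(0,\infty]$. The case $\rho=0$ is the Stokes/Cahn–Hilliard system and $\rho>0$ is model H. The value $\nu=\infty$ stands for the Cahn–Hilliard equation, and then all terms containing a velocity are deleted. The velocity has mean zero, and $\mathbf v^\epsilon(0)=0$ if $\rho>0$. We take $f(c)=\frac98(1-c^2)^2$, so that an interface has energy $2$ per unit length. Other multiples of this potential are obtained by rescaling.

In the limit $c^\epsilon\to2\chi-1$, where $\chi$ is a characteristic function. The limit system is the Mullins–Sekerka flow coupled to a two-phase flow with surface tension:
$$\begin{gathered}\rho(\partial_t\mathbf v+\mathbf v\cdot\nabla\mathbf v)-\nu\Delta\mathbf v+\nabla p=-2\chi\nabla\mu,\qquad\operatorname{div}\mathbf v=0,\\ 2\partial_t\chi+2\operatorname{div}(\chi\mathbf v)=\Delta\mu,\end{gathered}\tag{1.3}$$
$$\mu=\text{curvature of }\partial\{\chi=1\}\quad\text{on }\partial\{\chi=1\}.\tag{1.4}$$

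For $h\colon\mathbb T\to[0,\pi]$ let $\chi_h$ be the characteristic function of $\{|y|<h(x)\}$, and put $\Psi(p)=\sqrt{1+p^2}$. Given a trigonometric polynomial $P$ with $\min P=-1$, a small $\eta>0$ and $s>1$, we use the real analytic initial data
$$c_0^{\epsilon,s}=\tanh\frac{3d^s}{2\epsilon},\qquad d^s=\frac{\cos y-\cos h_0^s}{\Psi(\partial_xh_0^s)\sin h_0^s},\qquad h_0^s=\eta(s+P).\tag{1.5}$$
The function $d^s$ vanishes exactly on the curves $y=\pm h_0^s(x)$, and $|\nabla d^s|=1$ there. So if $s_\epsilon\to s$, the data $c_0^{\epsilon,s_\epsilon}$ are well prepared for these curves.

We write $c^\epsilon$ for the corresponding solutions. We call $\chi$ a *limit* of the family if $c^{\epsilon_j}\to2\chi-1$ in $C([0,T];L^1(\Omega))$ for all $T$, along some sequence $\epsilon_j\to0$. We say that the layer is *broken* at time $t$ if $\operatorname{Per}\chi(t)<4\pi$. In that case $\chi(t)$ vanishes on a set of vertical circles of positive measure, by Lemma 2.2.

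**Theorem 1.1.** *Let $\rho\ge0$ and $\nu\in(0,\infty]$. There are a cosine polynomial $P$ and a constant $C$ such that for every sufficiently small $\eta>0$ there exist $s_*>1$ and $t_*\in(0,C]$ with the following properties.*

1. *The system (1.3)–(1.4) has a strong solution $\chi_{\bar h}$ on $[0,t_*)$ with $\bar h(0)=h_0^{s_*}$, $\bar h>0$ and $\min\bar h(t)\to0$ as $t\to t_*$. For every family $s_\epsilon\to s_*$ we have $c^\epsilon\to2\chi_{\bar h}-1$ in $C([0,t_*];L^1(\Omega))$.*
2. *There is a family $s_\epsilon\to s_*$ for which this convergence holds on all bounded time intervals, with a continuation $\bar h\ge0$ that tends uniformly to the constant $\eta s_*$ as $t\to\infty$.*
3. *For every $T\ge t_*+C\eta^2$ there is a family $s_\epsilon\to s_*$ each of whose limits satisfies the following.*
   - *(a) The layer is broken at all times $t\ge T$.*
   - *(b) For $t\in(0,T)$ outside a set of measure $C\eta^2$, we have $\chi(t)=\chi_{h(t)}$ with a Lipschitz function $h(t)\ge0$. Along a subsequence the interfacial energies at these times converge to $4\int\Psi(h_x)\,dx\ge8\pi$, the energy of the two closed curves $y=\pm h$.*
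   - *(c) For $t\in(0,T)$ outside a set of measure $C$, these two curves meet.*
4. *There is a single family $s_\epsilon\to s_*$ with uncountably many different limits.*

All these limits are varifold solutions of the kind constructed in [9, 5], so such solutions are not unique for analytic data. Since $C$ does not depend on $T$, part 3(c) shows that a limit can be singular on a set of times of arbitrarily large measure. It is then not a classical flow restarted at a null set of times.

On both sides of $s_*$ we also prove a positive result.

**Theorem 1.2.** *In the situation of Theorem 1.1 there is an interval $J$, containing $s_*$ in its interior, such that the following holds for every family $s_\epsilon\to s\in J$. If $s>s_*$, then $c^\epsilon$ converges to a global strong solution of (1.3)–(1.4). For almost every $s<s_*$, it converges to a strong solution up to a collision time $t_0\le t_*$, and every limit is broken at all times $t\ge t_0+C\eta^2$.*

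Contact with zero velocity is a known source of non-uniqueness for curvature flow with a driving force; see Bellettini and Paolini [7] and also [11]. Here there is neither a force nor a comparison principle. The contact comes from the failure of the minimum principle for a third order flow.

Our relative energy argument splits the times according to the size of the dissipation, as in [13]. To carry it through a collision we need estimates that do not degenerate with the gap, and the fact that two diffuse interfaces in contact can only attract each other. A sign condition of this kind was proved by Röger and Tonegawa [14] for potentials bounded in $W^{1,p}$, $p>2$. Only $p=2$ is available here, and we give a direct proof for symmetric solutions.

We use the standard fact that (1.1)–(1.2) with smooth data has a unique global smooth solution, which depends continuously on the data; cf. [8, 1]. By uniqueness $c^\epsilon,\mu^\epsilon,v_1^\epsilon$ are even in $y$ and $v^\epsilon_2$ is odd. The energies
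$$E^\epsilon(c)=\int_\Omega\frac\epsilon2|\nabla c|^2+\frac{f(c)}\epsilon,\qquad\mathcal E^\epsilon=E^\epsilon(c^\epsilon)+\frac\rho2\|\mathbf v^\epsilon\|^2$$
satisfy
$$\frac d{dt}\mathcal E^\epsilon=-\|\nabla\mu^\epsilon\|^2-\nu\|\nabla\mathbf v^\epsilon\|^2.\tag{1.6}$$
Here and below $\|\cdot\|$ is the $L^2$-norm.

Section 2 contains the time-independent tools. In Section 3 we construct comparison solutions, derive the relative energy inequality and prove both theorems.

## 2 Preliminaries

The constants in this section are universal. For $u$ on $\mathbb T$ we write $\langle u\rangle$ for the mean and $|u|_r^2=\sum_{k\ne0}|k|^{2r}|\hat u_k|^2$. The duality on $\mathbb T$ is $\langle\cdot,\cdot\rangle$, and $\kappa(h)=-\partial_x\Psi'(h_x)$ is the curvature of a graph.

### 2.1 Layer Potentials on Touching Graphs

Let $\mathcal A$ be the set of Lipschitz functions with $0\le h\le1$ and $|h_x|\le1$. The trace $\zeta|_h=\zeta(\cdot,h(\cdot))$ is bounded from $H^1(\Omega)$ to $H^{1/2}(\mathbb T)$, uniformly in $h\in\mathcal A$. For $W\in H^{-1/2}(\mathbb T)$ of mean zero we define $U_hW\in H^1(\Omega)$, of mean zero, and $\mathcal S_hW$ by
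$$\int_\Omega\nabla U_hW\cdot\nabla\zeta=2\langle W,\zeta|_h+\zeta|_{-h}\rangle\quad\text{for all }\zeta\in H^1(\Omega),\qquad\mathcal S_hW=(U_hW)|_h.$$
The function $U_hW$ is even in $y$, and $\mathcal S_h$ is symmetric. The operator $\mathcal S_0$ is the Fourier multiplier $2\coth(\pi|k|)/|k|$.

**Lemma 2.1.** *Let $h,g\in\mathcal A$ and $\|g_{xx}\|\le1$. Then*
$$\|\nabla U_hW\|^2=4\langle W,\mathcal S_hW\rangle\ge c|W|_{-1/2}^2,\qquad|\mathcal S_hW|_{1/2}\le C|W|_{-1/2},\tag{2.1}$$
$$|(\mathcal S_h-\mathcal S_g)W|_1\le C\|h-g\|_{H^1}\|W\|_{H^1}.\tag{2.2}$$
*In particular $\mathcal S_h$ is an isomorphism onto $H^{1/2}(\mathbb T)/\mathbb R$.*

*Proof.* The upper bound in (2.1) is the trace theorem. For the lower bound, extend $\varphi\in H^{1/2}(\mathbb T)$ to $\tilde\varphi\in H^1(\mathbb T\times\mathbb R)$ and test with $\tilde\varphi(x,|y|-h(x))$.

For (2.2) we may assume by approximation that $h,g$ are smooth and positive. On $\{|y|\le2\}$ the Green function of $\Omega$ is $-\frac1{2\pi}\log|\sin\frac{x+iy}2|$ plus a smooth function, and the smooth part satisfies (2.2). Put $z_h^\pm(x)=x\pm ih(x)$ and, for either sign,
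$$\mathcal C_hu(x)=\mathrm{p.v.}\!\int_{\mathbb T}\cot\frac{z_h^+(x)-z_h^\pm(x')}2\,u(x')\,dx'.$$
These operators are bounded on $L^2$, uniformly in $h\in\mathcal A$. For the upper sign this is the theorem of Coifman, McIntosh and Meyer [10]. For the lower sign it follows from the resulting $L^2$-bound for the nontangential maximal function of the Cauchy integral, since $z^+_h(x)$ lies vertically above $z_h^-(x)$.

We have to estimate $(1+ih_x)\mathcal C_hW-(1+ig_x)\mathcal C_gW$ in $L^2$. Write $\delta=h-g$ and $W=u\,\partial_xz_g^\pm$, so that $\|u\|_{H^1}\le C\|W\|_{H^1}$. With $I_h=\mathcal C_h(u\,\partial_xz_h^\pm)$, the expression equals
$$(1+ih_x)\big(I_h-I_g\mp i\,\mathcal C_h(u\delta_x)\big)+i\delta_xI_g.$$
We have $\|I_g\|_\infty\le C\|u\|_{H^1}$, because $u\in C^{1/2}$ and $|\mathcal C_g(\partial_xz_g^\pm)|\le2\pi$. The kernel of $I_h$ is the $x'$-derivative of $-2\log\sin\frac12(z_h^+(x)-z_h^\pm(x'))$. Hence, for $h_\theta=g+\theta\delta$, an integration by parts gives
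$$\partial_\theta I_{h_\theta}=i\big(\delta\,\mathcal C_{h_\theta}u_x\mp\mathcal C_{h_\theta}(\delta u_x)\big).$$
Thus $\|I_h-I_g\|\le C\|\delta\|_\infty\|u_x\|$, and (2.2) follows. ∎

Let $\mathbf V$ be the space of divergence free $\boldsymbol\varphi\in H^1(\Omega)^2$ of mean zero with $\varphi_1$ even and $\varphi_2$ odd in $y$. For $\boldsymbol\varphi\in\mathbf V$ put
$$B(h,\boldsymbol\varphi)=\varphi_2|_h-h_x\varphi_1|_h=-\partial_x\int_0^{h}\varphi_1\,dy.$$
These two formulas and the trace theorem give, for $h,g$ as in Lemma 2.1,
$$\begin{gathered}\|B(h,\boldsymbol\varphi)\|\le C\|\nabla\boldsymbol\varphi\|,\qquad\|B(g,\boldsymbol\varphi)\|_{H^1}\le C\|\boldsymbol\varphi\|_{H^2},\\ \|B(h,\boldsymbol\varphi)-B(g,\boldsymbol\varphi)\|\le C\|h-g\|_{H^1}\|\boldsymbol\varphi\|_{H^2},\\ |\langle k,B(h,\boldsymbol\varphi)-B(g,\boldsymbol\varphi)\rangle|\le C\|k_x\|\min\{\|h-g\|_\infty\|\nabla\boldsymbol\varphi\|,\ \|h-g\|_\infty^{1/2}\|\boldsymbol\varphi\|\}.\end{gathered}\tag{2.3}$$
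Note that $B(0,\boldsymbol\varphi)=0$.

### 2.2 Geometric Background

For $\chi\in BV(\Omega;\{0,1\})$ we put
$$b(x)=\frac12\int\chi\,dy,\qquad L(y)=\int\chi\,dx,\qquad Z=\{b=0\}\cup\{b=\pi\}.$$
For Borel sets $A\subset\mathbb T$ we have $|D_x\chi|(A\times\mathbb T)\ge2|Db|(A)$ and $|D_y\chi|(A\times\mathbb T)\ge2|A\setminus Z|$. This gives Steiner's inequality
$$\operatorname{Per}\chi\ge2\int_{\mathbb T}\Psi(Db)-2|Z|,\tag{2.4}$$
where $\Psi(Db)$ is the total variation of the vector measure $(dx,Db)$.

**Lemma 2.2.** *(a) If $\int\chi\le1$ and $\operatorname{Per}\chi<4\pi$, then $|\{b=0\}|>0$.*

*(b) Let $g\in H^2(\mathbb T)$ with $0<m\le g\le1$ and $|g_x|\le\frac12$. If $\|b-g\|_{L^1}\le m^2/40$, then $\operatorname{Per}\chi\ge2\int\Psi(g_x)+2\langle\kappa(g),b-g\rangle$.*

*Proof.* (a) By (2.4), $|Z|>0$. If $b>0$ almost everywhere, then $|Z|\le\frac1{2\pi}$ and $|Db|(\mathbb T)\ge6$, which contradicts (2.4).

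(b) Let $\delta=b-g$. The measure $\Psi(Db)-\Psi(g_x)\,dx-\Psi'(g_x)D\delta$ is nonnegative, and it is at least $\frac12|D\delta|-2\,dx$. By (2.4) it suffices to show that its mass is at least $|Z|$, so let $|Z|>0$. On $Z$ we have $|\delta|\ge m$, while $|\{|\delta|\ge m/2\}|\le m/20$. Hence there is an interval of length $m/10$ on which $|D\delta|$ has mass at least $m/2$. The mass in question is therefore at least $m/4-m/5\ge|Z|$. ∎

We need two interpolation inequalities. For characteristic functions of perimeter at most $20$, and for $u\in BV(\mathbb T)$ of mean zero,
$$\|\chi-\chi'\|_{L^1}\le C\|\chi-\chi'\|_{H^{-1}}^{2/3},\qquad\|u\|\le C\|u\|_{H^{-1}}^{1/3}\,|Du|(\mathbb T)^{2/3}.\tag{2.5}$$
For the first, mollification at scale $r$ gives $\|\chi-\chi'\|^2\le Cr+Cr^{-2}\|\chi-\chi'\|_{H^{-1}}^2$. For the second, the primitive $U$ of $u$ with mean zero satisfies $\|u\|^2\le\|U\|_\infty|Du|(\mathbb T)$ and $\|U\|_\infty^2\le2\|U\|\|u\|$.

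### 2.3 Layers with Small Dissipation

Let $\epsilon_j\to0$ and let $c_j$ be smooth functions on $\Omega$. We put
$$\mu_j=-\epsilon_j\Delta c_j+\frac{f'(c_j)}{\epsilon_j},\qquad e_j=\frac{\epsilon_j}2|\nabla c_j|^2+\frac{f(c_j)}{\epsilon_j},\qquad\mathbf T_j=e_j\mathbf I-\epsilon_j\nabla c_j\otimes\nabla c_j.$$
Then $\operatorname{div}\mathbf T_j=\mu_j\nabla c_j$.

If $\mu_j$ is bounded in $L^2$, then $c_j$ is bounded in $L^\infty$. Indeed, $u=(|c_j|-2)_+$ satisfies $u-\epsilon_j^2\Delta u\le\epsilon_j|\mu_j|$, and the kernel of $(1-\epsilon_j^2\Delta)^{-1}$ is positive with $L^2$-norm at most $C/\epsilon_j$. We can therefore use the following result.

**Theorem 2.3** (Tonegawa [16]). *Suppose that $E^{\epsilon_j}(c_j)$ is bounded, $c_j\to2\chi-1$ in $L^1$ and $\mu_j\rightharpoonup m$ in $H^1$. Then there is an integral $1$-varifold, with weight measure $V$, multiplicity $\vartheta$ and unit tangent $\boldsymbol\tau$, such that along a subsequence*
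$$e_j\rightharpoonup2V,\qquad\mathbf T_j\rightharpoonup2\boldsymbol\tau\otimes\boldsymbol\tau\,V,\qquad\frac{\epsilon_j}2|\nabla c_j|^2-\frac{f(c_j)}{\epsilon_j}\to0\ \text{ in }L^1.$$
*Almost everywhere, $\vartheta$ is odd on the reduced boundary of $\{\chi=1\}$ and even off it. The first variation is absolutely continuous with respect to $V$ and is given by*
$$\int\boldsymbol\tau\otimes\boldsymbol\tau:\nabla\xi\,dV=\int_\Omega\chi\operatorname{div}(m\xi).\tag{2.6}$$

Given $\beta>0$, we call $\chi$ an *$\eta$-layer* if
$$\int\chi\le40\eta,\qquad|Z|\le\beta,\qquad|\{y\in(-1,1):L(y)\ge\tfrac14\}|\ge\eta.$$

**Proposition 2.4.** *There are $\beta,d_0>0$ such that the following holds for small $\eta$. Let $c_j$ be even in $y$ and converge in $L^1$ to $2\chi-1$, where $\chi$ is an $\eta$-layer. Assume that $E^{\epsilon_j}(c_j)\to E\le8\pi+4\eta^2$ and $\|\nabla\mu_j\|\le d\le d_0$. Then*
$$\chi=\chi_h,\qquad h\in\mathcal A,\qquad|h_x|\le C(\eta+d),\qquad E=4\int\Psi(h_x).$$
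*Moreover $\mu_j\rightharpoonup m$ in $H^1$ along a subsequence, and $F=m|_h-\kappa(h)$ is a nonnegative measure supported in $\{h=0\}$.*

*Proof.* Test $\operatorname{div}\mathbf T_j=\mu_j\nabla c_j$ with a field $\xi$ such that $\int\chi\operatorname{div}\xi\neq0$. This bounds the mean of $\mu_j$, so Theorem 2.3 applies. We have $V(\Omega)=E/2\le4\pi+2\eta^2$. Let $\lambda$ be the mean of $m$.

*Step 1: Almost every vertical circle is crossed twice.* Let $N(x)=\sum\vartheta$ and $\Theta_1(x)=\sum\vartheta|\tau_1|$, with sums over the vertical slice at $x$. Let $\Theta_2(y)=\sum\vartheta|\tau_2|$, with the sum over the horizontal slice at $y$. We use (2.6) with $\xi=(\varphi(x),0)$ and $\xi=(0,\varphi(y))$. The area formula and the trace bound for $m-\lambda$ on lines give constants $a_1,a_2$ such that almost everywhere
$$\Theta_1=a_1+2\lambda b+O(d),\qquad\Theta_2=a_2+\lambda L+O(d).\tag{2.7}$$
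Put $X=\int\tau_2^2\,dV=\int\Theta_2\,dy$. Since $\tau_2^2\le2(1-|\tau_1|)$ and $N\ge2$ off $Z$,
$$X\le2\Big(V(\Omega)-\int N\,dx\Big)\le4\beta+4\eta^2.\tag{2.8}$$

Evaluating (2.7) where $L\le7\eta$ bounds $a_2$ from below, and integrating in $y$ bounds it from above. This gives $|a_2|\le C(X+\eta|\lambda|+d)$. On a set of positive measure we have both $L\ge\frac14$ and $0\le\Theta_2\le X/\eta$. Therefore
$$|\lambda|\le C(X/\eta+d),\qquad|a_2|\le C(X+d),\qquad\lambda\ge-C(X+d).$$

Since $\int\Theta_1=V(\Omega)-X$, we get $a_1=2+O(\beta+\eta^2+d)$. For small $\beta,d_0,\eta$ it follows that $N\ge\Theta_1>1$, so $N\ge2$ almost everywhere. Now $V(\Omega)\ge4\pi$, and (2.8) improves to $X\le4\eta^2$. Consequently $|\lambda|$, $\Theta_2$ and $|\Theta_1-2|$ are at most $C(\eta+d)$. By the area formula $|\tau_2|\le C(\eta+d)$ holds $V$-almost everywhere. Hence $N=2$ almost everywhere.

*Step 2: The graph.* Let $\omega_x=\sum\vartheta|\tau_1|\delta_y$ on the slice at $x$. We test the first variation with $(\varphi(x)\zeta(y),0)$. As it is absolutely continuous and $|\tau_1|\ge\frac34$, the function $x\mapsto\omega_x(\zeta)$ is absolutely continuous for every smooth $\zeta$.

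The measure $\omega_x$ is even and is a sum of two point masses with weights in $[\frac34,1]$. So it is either a multiple of $\delta_{h(x)}+\delta_{-h(x)}$ with $h(x)\in[0,\pi]$, or it charges both $0$ and $\pi$. By continuity the second case occurs for all $x$ or for none. If it occurred for all $x$, the even function $\chi$ would be constant.

Thus $\cos h=\omega_x(\cos)/\omega_x(1)$ is absolutely continuous. Where $0<h<\pi$, the graph of $h$ has tangent $\boldsymbol\tau$. Hence $h$ is Lipschitz with $|h_x|\le C(\eta+d)$, and $E=4\int\Psi(h_x)$.

Where $0<h<\pi$ the multiplicity is one, so $\chi$ jumps across the graphs. It follows that $\chi=\chi_h$ or $\chi=1-\chi_h$. In the second case the third condition on an $\eta$-layer forces $\min h<1$, so $h<2$, which contradicts the first condition. Hence $\chi=\chi_h$ and $h\in\mathcal A$.

*Step 3: $c_j(\cdot,0)\to1$ in measure.* Multiply the second component of $\operatorname{div}\mathbf T_j=\mu_j\nabla c_j$ by $\varphi(x)\zeta(y)$, where $\zeta=1$ on $[0,2]$ and $\zeta(\pi)=0$. Integrate over $\Omega'=\{0<y<\pi\}$. Since $\partial_yc_j(x,0)=0$,
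$$\int e_j(x,0)\varphi=\int\big(\mu_j(c_j+1)\big)(x,0)\,\varphi+\int_{\Omega'}(c_j+1)\varphi\,\partial_y(\mu_j\zeta)-\int_{\Omega'}\big(\mathbf T_j\nabla(\varphi\zeta)\big)_2.\tag{2.9}$$
With $\varphi=1$ we see that $e_j(\cdot,0)$ is bounded in $L^1$, so $|c_j(\cdot,0)|\to1$ in measure. The limit energy vanishes off the graphs. Hence, in measure, $c_j(\cdot,\pi)\to-1$ on $\mathbb T$ and $c_j(\cdot,0)\to1$ on $\{h>0\}$.

To treat $\{h=0\}$, let $q_j^\pm(x)$ be the integral of $e_j(x,\cdot)$ over $\{y\in(0,\pi):\pm c_j>0\}$, with the set $\{c_j=0\}$ counted half for each sign. The function
$$G(c)=\frac{(1-|c|)(2+|c|)}{3(1+|c|)}$$
satisfies $G(\pm1)=0$ and $2fG'+f'G=-2f\operatorname{sgn}c$. Multiply the definition of $\mu_j$ by $G(c_j)\varphi(x)$ and integrate. By equipartition of energy, $\int\varphi\operatorname{sgn}(c_j)e_j\to0$. That is, $q_j^+-q_j^-\rightharpoonup0$.

Next let $\sigma_j=\int_0^\pi(\mathbf T_j)_{11}\,dy$. The function $\sigma_j-\int_0^\pi\mu_j(c_j+1)\,dy$ has the derivative $-\int_0^\pi(c_j+1)\partial_x\mu_j\,dy$, which is bounded in $L^2$. So $\sigma_j$ converges strongly in $L^1$, and its limit is $2/\Psi(h_x)$. Also
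$$0\le q_j^++q_j^--\sigma_j=\int_0^\pi\epsilon_j(\partial_xc_j)^2\,dy\rightharpoonup\frac{2h_x^2}{\Psi(h_x)}.$$
Thus every weak limit of $|q_j^++q_j^--2|$ is at most $Ch_x^2$.

A transition between $-1$ and $0$ costs energy at least $1$. Consider a slice with $c_j(x,\pi)$ near $-1$. If $c_j(x,0)$ is near $1$, then $q_j^-\ge1-o(1)$. If it is near $-1$, then either $q_j^+=0$ or $q_j^-\ge2-o(1)$. In all cases
$$2\cdot\mathbf 1_{\{c_j(\cdot,0)<0\}}\le|q_j^++q_j^--2|+q_j^--q_j^++o(1),$$
with a bounded error that tends to zero in measure. Every weak limit of the left side is therefore at most $Ch_x^2$, which vanishes almost everywhere on $\{h=0\}$. This proves Step 3.

*Step 4: The sign.* The limit $2\tau_2^2V$ of $\epsilon_j(\partial_xc_j)^2$ does not charge $\{y=0\}$. By the Cauchy–Schwarz inequality, neither does any limit of $|(\mathbf T_j)_{21}|$. So we can pass to the limit in (2.9), and Step 3 gives
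$$\lim_j\int e_j(x,0)\varphi=2\int m|_h\,\varphi-2\int\Psi'(h_x)\varphi_x=2\langle F,\varphi\rangle.$$
Hence $F\ge0$. On $\{h>0\}$, identity (2.6) with vertical fields supported near the upper graph gives $F=0$. ∎

From now on $\beta$ and $d_0$ are fixed.

**Lemma 2.5.** *There is $\beta_0\in(0,\frac1{100})$ such that the following holds for small $\eta$. Let $h\ge0$, $\eta\le\langle h\rangle\le3\eta$ and $\|h_x\|^2\le(1+\beta_0)^2\frac6\pi\eta^2$. If $\|\chi-\chi_h\|_{L^1}\le\beta_0^2\eta$, then $\chi$ is an $\eta$-layer.*

*Proof.* If $u\ge0$ has a zero, then $12(\int u)^2\le|\{u>0\}|^3\|u_x\|^2$. This follows by integrating by parts against $x-x_0$ on each component of $\{u>0\}$, where $x_0$ is its midpoint. For $u=(h-\beta_0\eta)_+$ we get $|\{h\le\beta_0\eta\}|\le C\beta_0$. As $h\le C\eta$, this gives $|Z|\le C\beta_0\le\beta$.

Since $\|h-\langle h\rangle\|^2\le2\eta^2$, the set $\{h\ge\frac34\eta\}$ has measure at least $\frac12$. Otherwise the positive part of $h-\langle h\rangle$ would have integral at most $\eta$, and the negative part a larger one. This yields the condition on $L$. The volume bound follows from $\int\chi_h\le12\pi\eta$. ∎

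## 3 Proof of Theorems 1.1 and 1.2

Constants may now depend on $\rho$, $\nu$ and $P$, but not on $\eta$, $s$ or time. The number $\eta$ is small and fixed.

### 3.1 The Comparison Solutions

Let $P(t)$ solve $\mathcal S_0\partial_tP=P_{xx}$ with initial value $P$. Its $k$-th mode decays at the rate $\lambda_k=\frac12k^3\tanh(\pi k)$.

**Lemma 3.1.** *There is a cosine polynomial $P$ of mean zero with*
$$\min P=-1,\qquad\|P_x\|^2\le(1+\beta_0)\tfrac6\pi,\qquad a_*:=-\inf_{x,t}P(x,t)\in(1,2).$$

*Proof.* Let $Q=-\sum_{k=1}^Kk^{-2}\cos kx+M^{-5/2}\cos Mx$. The first term has a unique nondegenerate minimum at $0$. The second is even and tends to zero in $C^2$ as $M\to\infty$. So for large $M$ the minimum of $Q$ is at $0$, and
$$\partial_tQ(0,0)=\sum_{k\le K}k^{-2}\lambda_k-M^{-5/2}\lambda_M<0.$$
As $M\to\infty$ and then $K\to\infty$, we have $\|Q_x\|^2/Q(0)^2\to6/\pi$. Take $P=Q/|Q(0)|$. The bound $\|P_x(t)\|^2\le2$ gives $a_*<2$. ∎

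We fix this $P$ and put $J=[\frac12(1+a_*),3]$. To continue the limit system past a collision we set $h^\sharp=h+\max\{0,-\min h\}$ and consider
$$\begin{gathered}h_t=W+B(h^\sharp,\mathbf v),\qquad\mathcal S_{h^\sharp}W+\kappa(h)=\text{const}(t),\\ \rho\int_\Omega(\mathbf v_t+\mathbf v\cdot\nabla\mathbf v)\cdot\boldsymbol\varphi+\nu\int_\Omega\nabla\mathbf v:\nabla\boldsymbol\varphi=-4\langle\kappa(h),B(h^\sharp,\boldsymbol\varphi)\rangle\quad(\boldsymbol\varphi\in\mathbf V),\end{gathered}\tag{3.1}$$
with $\langle W\rangle=0$ and $\mathbf v\in\mathbf V$. As long as $h>0$, this is (1.3)–(1.4) for $\chi=\chi_h$ and $\mu=-U_hW+\text{const}(t)$.

**Theorem 3.2.** *For $s\in J$ there are global solutions $(h^s,W^s,\mathbf v^s)$ of (3.1) with $h^s(0)=h_0^s$ and $\rho\mathbf v^s(0)=0$. The function $h^s_t$ is continuous in $(x,t)$, and*
$$\|h^s_x\|_{H^2}+\|h^s_t\|_{H^1}+\|W^s\|_{H^1}+\|\mathbf v^s\|_{H^2}+\rho\|\mathbf v^s_t\|\le C\eta e^{-ct},\qquad\|h^s_t\|_{L^2(0,\infty;H^{5/2})}\le C\eta,\tag{3.2}$$
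$$|h^s-\eta(s+P(t))|\le C\eta^2,\qquad|h^s-h^{s'}-\eta(s-s')|\le C\eta^2|s-s'|.\tag{3.3}$$

*Proof.* Let $\Pi$ project onto the modes $1\le|k|\le n$, where $n\ge\deg P$. We use the Galerkin system
$$h_t=W+\Pi B(h^\sharp,\mathbf v),\qquad W=\Pi W,\qquad\Pi\mathcal S_{h^\sharp}W=-k,\qquad k=\Pi\kappa(h).$$
In the momentum equation we replace $\kappa(h)$ by $k$ and restrict $\mathbf v,\boldsymbol\varphi$ to modes of order at most $n$. Put
$$\Lambda=\|h_x\|_{H^2}+\|W\|_{H^1}+\|\mathbf v\|_{H^2}.$$
We work on time intervals where $\Lambda\le a$, for a small constant $a$. There the system is a locally Lipschitz ordinary differential equation, by (2.1)–(2.3), and $\langle h\rangle=\eta s$.

*Step 1: Differences.* Let $(\hat h,\hat W,\hat{\mathbf v})$ be a second solution with $\hat\Lambda\le a$. Put $\delta=h-\hat h$, $\Xi=W-\hat W$ and $\mathbf w=\mathbf v-\hat{\mathbf v}$. Since $\Psi'(p)=p+O(p^3)$ and $H^{3/2}$ is an algebra, we have $|k-\hat k+\delta_{xx}|_{1/2}\le Ca^2|\delta|_{5/2}$. By (2.2),
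$$\Pi\mathcal S_{h^\sharp}\Xi=\delta_{xx}+r,\qquad|r|_{1/2}\le Ca^2|\delta|_{5/2}+C\hat\Lambda\|\delta\|_{H^1}.$$
With (2.1) this gives
$$\langle-\delta_{xx},\Xi\rangle\le-c\big(|\Xi|_{-1/2}^2+|\delta|_{5/2}^2\big)+C\hat\Lambda^2\|\delta\|_{H^1}^2.$$
Write $B'=B(h^\sharp,\cdot)-B(\hat h^\sharp,\cdot)$. The equations yield
$$\begin{aligned}\frac d{dt}\Big(2\|\delta_x\|^2+\frac\rho2\|\mathbf w\|^2\Big)+\nu\|\nabla\mathbf w\|^2={}&4\langle-\delta_{xx},\Xi+B'\hat{\mathbf v}\rangle-4\langle k-\hat k+\delta_{xx},B(h^\sharp,\mathbf w)\rangle\\&-4\langle\hat k,B'\mathbf w\rangle-\rho\int(\mathbf w\cdot\nabla\hat{\mathbf v})\cdot\mathbf w.\end{aligned}$$
Using (2.3) and the smallness of $a$, we obtain
$$\frac d{dt}\Big(2\|\delta_x\|^2+\frac\rho2\|\mathbf w\|^2\Big)+c\big(|\Xi|_{-1/2}^2+|\delta|_{5/2}^2+\|\nabla\mathbf w\|^2\big)\le C\hat\Lambda^2\langle\delta\rangle^2.\tag{3.4}$$

*Step 2: The initial velocity.* Let $h_0=h_0^s$. Let $\mu_0=-U_{h_0}W_0+\text{const}$ have the trace $\kappa(h_0)$ on both graphs. We claim that $\|W_0\|_{H^1}\le C\eta$.

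Choose a smooth odd function $\zeta$ on $\mathbb T$ with $\zeta(y)=y$ for $|y|\le1$. Let $\Phi_\theta$ be the flow of the field $(1,\zeta(y)P_x/(s+P))$. This flow does not depend on $\eta$, and it maps $(x,\pm h_0(x))$ to $(x+\theta,\pm h_0(x+\theta))$.

Off the graphs, $\mu_0\circ\Phi_\theta$ solves $\operatorname{div}(\mathbf A_\theta\nabla u)=0$, with uniformly elliptic matrices $\mathbf A_\theta$ that are smooth in $\theta$ and independent of $\eta$. On the graphs it equals the $y$-independent function $\kappa(h_0)(x+\theta)$. By the Lax–Milgram lemma, for small $|\theta|$ its $\theta$-derivatives are $O(\eta)$ in the Dirichlet norm. For even $u\in H^1(\Omega)$ we have
$$4\langle W_0(\cdot+\theta),u|_{h_0}\rangle=-\int\mathbf A_\theta\nabla(\mu_0\circ\Phi_\theta)\cdot\nabla u.$$
Differentiating twice in $\theta$ and using the extension from Lemma 2.1 gives $|W_0|_{3/2}\le C\eta$, which proves the claim.

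Now $W(0)$ is the Galerkin approximation of $W_0$ for the form in (2.1). Hence
$$|W(0)-\Pi W_0|_1\le n^{3/2}|W(0)-\Pi W_0|_{-1/2}\le Cn^{3/2}|W_0-\Pi W_0|_{-1/2}\le C\eta.$$
With the momentum equation we get $\Lambda(0)\le C\eta$ and $Y(0)\le C\eta^2$, where $Y=2\|h_{tx}\|^2+\frac\rho2\|\mathbf v_t\|^2$.

*Step 3: Global bounds.* Apply (3.4) to a solution and its time translates, for which $\langle\delta\rangle=0$. This gives
$$Y(t)\le C\eta^2e^{-ct},\qquad\int\big(|W_t|^2_{-1/2}+|h_t|_{5/2}^2+\|\nabla\mathbf v_t\|^2\big)\,dt\le C\eta^2.$$
From (2.2) with $g=0$ and from (2.3) we also have
$$\|h_x\|_{H^2}\le C\|k_x\|\le C\|W\|_{H^1}\le C\big(\|h_{tx}\|+\|\mathbf v\|_{H^2}\big),$$
$$\|\mathbf v\|_{H^2}\le C\big(\rho\|\mathbf v_t\|+\Lambda^2+(\eta+a)^{1/2}\Lambda\big).$$
Hence $\Lambda\le C\sqrt Y\le C\eta e^{-ct}<a$. So the Galerkin solutions are global and satisfy (3.2). Inequality (3.4) for two values of $s$ gives the second part of (3.3).

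By the Arzelà–Ascoli theorem, a subsequence of the functions $h$ converges as $n\to\infty$ for all $s\in J$. The bounds allow us to pass to the limit in the equations. They also show that $W$ and $B(h^\sharp,\mathbf v)$, and hence $h_t$, are continuous.

*Step 4: The linear approximation.* Testing the momentum equation with $\mathbf v$ and using (2.3) gives $\int\|\nabla\mathbf v\|^2dt\le C\eta^4$. By (2.2), the function $u=h-\eta(s+P(t))$ therefore satisfies $\mathcal S_0u_t-u_{xx}=r$ with $\int|r|_{1/2}^2\,dt\le C\eta^4$. Testing with $u_t$ gives $\|u_x\|\le C\eta^2$. ∎

By (3.3), $\inf_{x,t}h^s$ is continuous and strictly increasing in $s$, and it changes sign on $J$. Let $s_*$ be its zero. Let $t_0(s)\in(0,\infty]$ be the first time at which $\min h^s=0$, and put $t_*=t_0(s_*)$. By (3.2), $h^s(t)\to\eta s$ uniformly and $t_*\le C$. We have $t_0(s)\le t_*$ for $s<s_*$, and $t_0(s)=\infty$ for $s>s_*$.

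We call $s<s_*$ *transversal* if $h^s_t<0$ at every zero of $h^s$ at time $t_0(s)$.

**Lemma 3.3.** *Almost every $s\in(\min J,s_*)$ is transversal.*

*Proof.* Let $S(t)$ be the smallest $s\in J$ with $\min h^s(t)\ge0$. By (3.2) and (3.3), $S$ is Lipschitz. By the area formula, for almost every $s$ the derivative $S'$ exists and is nonzero at all points of $S^{-1}(s)$.

For such $s$ we have $S<s$ before $t_0=t_0(s)$ and $S(t_0)=s$, so $S'(t_0)>0$. For $t<t_0$, (3.3) gives $h^s(x,t)\ge\frac\eta2(s-S(t))$. Hence $h_t^s(x,t_0)\le-\frac\eta2S'(t_0)$ at every zero $x$. ∎

### 3.2 Auxiliary Results

Let $\epsilon_j\to0$ and $s_j\to s\in J$, and let $(c_j,\mu_j,\mathbf v_j)$ be the solutions with data (1.5). By (1.6) and the usual compactness arguments [9, 5], a subsequence has the following properties on bounded time intervals.

- $c_j\to2\chi-1$ in $C_tL^2$, and $\mathbf v_j\rightharpoonup\mathbf v$ in $L^2_tH^1$. If $\rho>0$, then also $\mathbf v_j(t)\to\mathbf v(t)$ in $L^2$ for almost every $t$, and $\mathbf v\in C_tL^2$.
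- The mean-free part $\tilde\mu_j$ of $\mu_j$ converges weakly in $L^2_tH^1$ to some $\mu$, and (1.3) holds weakly.
- $\mathcal E^{\epsilon_j}(t)\to\mathcal E(t)$ for every $t$, and the measures $\|\nabla\mu_j\|^2dt$ converge weakly.

Let $\gamma\ge\|\nabla\mu\|^2$ be the density of the absolutely continuous part of the last limit, and put $D=\gamma+\nu\|\nabla\mathbf v\|^2$. Then $\|\partial_t\chi\|_{H^{-1}}\le C\sqrt D$, and for $t'<t$
$$2\operatorname{Per}\chi(t)\le\mathcal E(t)\le\mathcal E(t')-\int_{t'}^tD,\qquad\mathcal E(0)=4\int\Psi(\eta P_x)\le8\pi+2\eta^2\|P_x\|^2.\tag{3.5}$$
In particular $\mathcal E\le8\pi+4\eta^2$.

**Lemma 3.4.** *Almost every $t$ has the following properties.*

1. *$E^{\epsilon_j}(c_j(t))\to\mathcal E(t)-\frac\rho2\|\mathbf v(t)\|^2$.*
2. *$\mu(t)$ is harmonic in every ball on which $\chi(t)$ is constant.*
3. *For every bounded linear functional $\ell$ on $H^1(\Omega)$,*
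$$\liminf_j\Big(\ell\big(\tilde\mu_j(t)-\mu(t)\big)+\|\nabla\mu_j(t)-\nabla\mu(t)\|^2\Big)\le\gamma(t)-\|\nabla\mu(t)\|^2.$$

*Proof.* The first property follows from the convergences above.

For the second, let $\varphi\ge0$ be a test function. The function $t\mapsto\int\chi\varphi$ is absolutely continuous, so its derivative vanishes almost everywhere on the set where it equals $0$ or $\int\varphi$. At those times $\int\chi\mathbf v\cdot\nabla\varphi=0$, and therefore $\int\nabla\mu\cdot\nabla\varphi=0$. We apply this to countably many $\varphi$ whose span is dense in the test functions of each rational ball.

For fixed $\ell$, the third property follows from Fatou's lemma on time intervals and Lebesgue differentiation. Because of the quadratic term, it extends from a countable dense set of functionals to all of them. ∎

Fix $d_1\le d_0/3$ so small that the slopes $p$ allowed by Proposition 2.4 with $d=3d_1$ satisfy $p^2\le2(1+\beta_0)(\Psi(p)-1)$. We call $t$ *fast* if $D(t)\ge d_1^2$. We call $t$ *intact* if it is as in Lemma 3.4, it is not fast, and $\chi(t)$ is an $\eta$-layer.

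**Lemma 3.5.** *At an intact time, $\chi=\chi_h$ with $h\in\mathcal A$ as in Lemma 2.5, and*
$$\mathcal E=4\int\Psi(h_x)+\frac\rho2\|\mathbf v\|^2,\qquad\mu=-U_hW\ \text{ for some }W.$$
*If $h>0$, then $\|h_x\|^2\le CD$. If $\varphi\in H^1(\mathbb T)$ has mean zero, $\|\varphi\|\le cd_1$ and $\varphi\le0$ on $\{h=0\}$, then*
$$\langle\mu|_h-\kappa(h),\varphi\rangle\le\gamma-\|\nabla\mu\|^2.\tag{3.6}$$

*Proof.* Lemma 3.4(3) with $\ell=0$ gives a subsequence with $\|\nabla\mu_j\|\le2\sqrt\gamma+o(1)$. Proposition 2.4 yields $h$ and the formula for $\mathcal E$. The hypotheses of Lemma 2.5 on $h$ follow from conservation of mass, (3.5) and the choice of $d_1$. If $h>0$, then $\kappa(h)=m|_h$, and testing with $h-\langle h\rangle$ gives $\|h_x\|\le C\|\nabla m\|\le C\sqrt\gamma$.

By Lemma 2.1 there is $W$ such that $\mu+U_hW$ is constant on the graphs. This function is harmonic off the graphs and has mean zero, so it vanishes.

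For (3.6) take $\ell(u)=-\langle u|_h,\varphi\rangle$, so that $|\ell(u)|\le\frac12d_1\|\nabla u\|$. Along a subsequence realizing the lower limit in Lemma 3.4(3), eventually $\|\nabla\mu_j\|\le3d_1$. Proposition 2.4 gives a weak limit $m$ with $\langle m|_h-\kappa(h),\varphi\rangle\le0$. We also have $\ell(m-\mu)\le\gamma-\|\nabla\mu\|^2$. Adding these two inequalities proves (3.6). ∎

Define
$$T'=\sup\{t:\mathcal E(t)\ge8\pi-2\eta^2\},\qquad A(t)=\int_{(0,t)\cap\{\text{fast}\}}D.$$
By (3.5), $A(t)\le6\eta^2$ for $t<T'$.

**Lemma 3.6.** *Almost every $t<T'$ is fast or intact. For every $t<T'$ there are times $t_k$, each intact or equal to $0$, with*
$$\limsup_k\big(|t-t_k|+\|\chi(t)-\chi(t_k)\|_{H^{-1}}\big)\le CA(t).\tag{3.7}$$

*Proof.* Let $t_1\le T'$ be maximal such that $\chi$ is an $\eta$-layer on $[0,t_1)$. Let $t\le t_1$ with $t<T'$, and let $t'$ be the supremum of $0$ and the intact times up to $t$. Almost every time in $(t',t)$ is fast, so $\int_{t'}^t(1+\sqrt D)\le CA(t)$. This gives (3.7).

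By (2.5), $\|\chi(t)-\chi(t_k)\|_{L^1}\le C\eta^{4/3}<\frac12\beta_0^2\eta$ for large $k$. If $t_1<T'$, then Lemma 2.5 and continuity in $L^1$ show that $\chi$ is an $\eta$-layer near $t_1$. This contradicts maximality, so $t_1=T'$. ∎

#### 3.2.1 The Relative Energy

Let $(\bar h,\bar W,\bar{\mathbf v})$ be the solution of Theorem 3.2 for the parameter $s$, and let $b(t)$ be associated with $\chi(t)$ as in Section 2.2. Put
$$\bar\kappa=\kappa(\bar h),\qquad g=\bar h^\sharp,\qquad\delta=b-\bar h,\qquad\mathbf w=\mathbf v-\bar{\mathbf v},$$
$$R=\mathcal E-4\int\Psi(\bar h_x)-4\langle\bar\kappa,\delta\rangle-\rho\int\mathbf v\cdot\bar{\mathbf v}+\frac\rho2\|\bar{\mathbf v}\|^2.$$
Then $\langle\delta\rangle=0$, $R(0)=0$, and $R-\mathcal E$ is absolutely continuous. At intact times $R\ge c\|\delta\|_{H^1}^2$, by the convexity of $\Psi$. At other times $R$ may be negative, and this is what detects the break-up.

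**Lemma 3.7.** *Let $T<T'$. Suppose that $\bar h_t\le0$ on $\{b=0\}$ at almost every intact time in $(0,T)$. Then $R\le-\frac12A$ on $[0,T]$, and $\delta=0$ at the intact times in $[0,T]$.*

*Proof.* By (3.5) we have $R(t)\le\int_0^tQ$, where
$$Q=-D-4\langle\bar\kappa_t,\delta\rangle-4\langle b_t,\bar\kappa\rangle-\rho\int\mathbf v_t\cdot\bar{\mathbf v}-\rho\int\bar{\mathbf v}_t\cdot\mathbf w.$$
The derivatives $b_t$ and $\mathbf v_t$ are given by (1.3).

*Fast times.* By (1.3) and (3.2), the last three terms of $Q$ are bounded by $C\eta(\sqrt D+D+\eta)\le C\eta D$. In the second term we split $\delta(t)=\delta(t_k)+(\delta(t)-\delta(t_k))$, with $t_k$ from (3.7). The first part is bounded in $H^1$. By (2.5), the second has $L^2$-norm at most $CA(t)^{1/3}+o(1)$. Hence
$$|\langle\bar\kappa_t,\delta\rangle|\le C\eta+C\|\bar h_t\|_{H^2}A(t)^{1/3}.$$
Interpolation in (3.2) gives $\|\bar h_t\|_{L^3_tH^2}\le C\eta$. The fast times in $(0,t)$ have measure at most $CA(t)$. By Hölder's inequality, the integral of $Q$ over them is at most $-A(t)+C\eta A(t)\le-\frac12A(t)$.

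*Intact times.* Here $b=h$ and $b_t=W+B(h,\mathbf v)$. Moreover $\|\nabla\mu\|^2=4\langle W,\mathcal S_hW\rangle$, and the force in (1.3) acts on $\boldsymbol\varphi\in\mathbf V$ as $-4\langle\mu|_h,B(h,\boldsymbol\varphi)\rangle$. Taylor's formula and (3.6) with $\varphi=4\bar h_t$ give
$$\begin{aligned}-4\langle\bar\kappa_t,\delta\rangle&\le-4\langle\kappa(h)-\bar\kappa,\bar h_t\rangle+C\|\bar h_{tx}\|_\infty\|\delta_x\|^2\\&\le-4\langle\mu|_h-\bar\kappa,\bar h_t\rangle+\gamma-\|\nabla\mu\|^2+C\|\bar h_{tx}\|_\infty\|\delta_x\|^2.\end{aligned}$$
Put $\Xi=W-\bar W$ and $B'=B(h,\cdot)-B(g,\cdot)$. Up to a constant,
$$\mu|_h-\bar\kappa=-\mathcal S_h\Xi-(\mathcal S_h-\mathcal S_g)\bar W.$$
Inserting $\bar h_t=\bar W+B(g,\bar{\mathbf v})$ and the two momentum equations, we obtain
$$\begin{aligned}Q\le{}&-4\langle\Xi,\mathcal S_h\Xi\rangle-\nu\|\nabla\mathbf w\|^2-4\langle\Xi,(\mathcal S_h-\mathcal S_g)\bar W\rangle+4\langle\mu|_h-\bar\kappa,B'\bar{\mathbf v}\rangle\\&-4\langle\bar\kappa,B'\mathbf w\rangle-\rho\int(\mathbf w\cdot\nabla\bar{\mathbf v})\cdot\mathbf w+C\|\bar h_{tx}\|_\infty\|\delta_x\|^2.\end{aligned}$$
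Since $h\ge0$, we have $-\min\bar h\le\|\delta\|_\infty$, and so $\|h-g\|_{H^1}\le C\|\delta\|_{H^1}$. By (2.1)–(2.3), (3.2) and Young's inequality,
$$Q\le C(1+\|\bar h_{tx}\|_\infty)\|\delta\|_{H^1}^2.$$

Altogether, for $t\le T$,
$$R(t)+\tfrac12A(t)\le C\int_{(0,t)\cap\{\text{intact}\}}(1+\|\bar h_{tx}\|_\infty)\|\delta\|_{H^1}^2.$$
The weight is integrable on $(0,T)$ by (3.2), and $\|\delta\|_{H^1}^2\le CR$ at intact times. By Gronwall's lemma the right side vanishes. ∎

**Proposition 3.8.** *Let $t_0=t_0(s)$. Then $\chi(t)=\chi_{\bar h(t)}$ for $t\le t_0$. If $s$ is transversal, then $\mathcal E(t)<8\pi-2\eta^2$ for all $t>t_0+6\eta^2/d_1^2$.*

*Proof.* Suppose that $A=0$ and $\chi=\chi_{\bar h}$ on $[0,t_1]$, where $0\le t_1<\min\{t_0,T'\}$. On a short further interval $\delta$ is small in $L^1$. At intact times it is uniformly Lipschitz, hence uniformly small, so $b>0$. Lemma 3.7 applies and gives $R\le-\frac12A$.

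On the other hand, Lemma 3.4(1) gives $\mathcal E\ge2\operatorname{Per}\chi+\frac\rho2\|\mathbf v\|^2$ almost everywhere. By Lemma 2.2(b), $R\ge0$ almost everywhere on this interval. So $A=0$, almost all times in the interval are intact, and $\chi=\chi_{\bar h}$ there.

By continuation, $\chi=\chi_{\bar h}$ up to $\min\{t_0,T'\}$. If $T'<t_0$, lower semicontinuity of the perimeter would give $\mathcal E(T'+)\ge8\pi$, contrary to the definition of $T'$. This proves the first assertion.

Now let $s$ be transversal and $T'>t_0$. At intact times shortly after $t_0$, the function $b$ is uniformly close to $\bar h(t_0)$. Its zeros are thus close to those of $\bar h(t_0)$, so $\bar h_t<0$ on $\{b=0\}$ by continuity. Lemma 3.7 gives $b=\bar h$ at these times. This is impossible, since $\min\bar h<0$ shortly after $t_0$. So almost every time shortly after $t_0$ is fast.

Let $t_1\in(t_0,T']$ be maximal such that almost every time in $(t_0,t_1)$ is fast. If $t_1<T'$, Lemma 3.7 on $[0,t_1]$ gives $R(t_1)\le-\frac12A(t_1)<0$. As $\mathcal E$ is non-increasing, $R$ stays negative shortly after $t_1$. So there are no intact times there, which contradicts maximality. Hence $t_1=T'$ and $d_1^2(T'-t_0)\le6\eta^2$. ∎

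### 3.3 The Proof of the Main Results

Theorem 1.2 and part 1 of Theorem 1.1 follow from Proposition 3.8, Lemma 3.3 and (3.5), since the subsequence was arbitrary. Let $\bar h=h^{s_*}$. We write $c^{\epsilon,s}$ and $\mathcal E^{\epsilon,s}$ for the solution with data (1.5) and its energy.

*Part 2.* For each $s>s_*$ in $J$ we have $c^{\epsilon,s}\to2\chi_{h^s}-1$ on bounded time intervals. By (3.3), $h^s\to\bar h$ uniformly as $s\downarrow s_*$. It suffices to let $s_\epsilon\downarrow s_*$ slowly enough.

*Part 3.* Fix $T>t_*+6\eta^2/d_1^2$. Choose $s^-<s_*<s^+$ in $J$ with $s^-$ transversal. By Proposition 3.8 and (3.5), for small $\epsilon$,
$$\mathcal E^{\epsilon,s^-}(T)<8\pi-\eta^2<\mathcal E^{\epsilon,s^+}(T).$$
For fixed $\epsilon$ the energy is continuous in $s$. So the equation $\mathcal E^{\epsilon,s}(T)=8\pi-\eta^2$ has a root in $(s^-,s^+)$. Let $s_\epsilon$ be a root closest to $s_*$. By Lemma 3.3 we can take $s^\pm$ arbitrarily close to $s_*$, and hence $s_\epsilon\to s_*$.

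Every limit of this family has $\mathcal E(T)=8\pi-\eta^2$. So (a) follows from (3.5). As $T\le T'$, statement (b) follows from Lemmas 3.5 and 3.6, because the fast times in $(0,T)$ have measure at most $6\eta^2/d_1^2$.

For (c) we first show that there is a constant $a>0$ with
$$\mathcal E(t_1)>8\pi+4a\eta^2\quad\text{at every intact time }t_1<T.\tag{3.8}$$
Suppose that this fails at $t_1$, and let $\Sigma$ be the set of $t\ge t_1$ with $|Db(t)|(\mathbb T)\le\eta/2$. For small $a$, the inequality $\int\Psi(Db)\le2\pi+2a\eta^2$ implies $t\in\Sigma$. In particular $t_1\in\Sigma$, by Lemma 3.5. The set $\Sigma$ is closed by lower semicontinuity.

For $t\in\Sigma$ we have $\eta/2\le b\le4\eta$. By continuity in $L^1$, $|Z|\le a\eta^2$ at nearby times. By (2.4) and (3.5), those times in $[t_1,\infty)$ belong to $\Sigma$ as well. Hence $\Sigma=[t_1,\infty)$. Then $|Z|=0$ at time $T$ and $\mathcal E(T)\ge8\pi$, a contradiction. This proves (3.8).

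At an intact time with $h>0$, Lemma 3.5 and (3.8) give $4a\eta^2\le\mathcal E-8\pi\le CD$. Since $\int_0^TD\le6\eta^2$, these times have measure at most $C$. This proves (c).

*Part 4.* Take $T$ as in part 3 and so large that $\bar h(T)>0$. The function
$$\phi_\epsilon(s)=\|c^{\epsilon,s}(T)+1-2\chi_{\bar h(T)}\|_{L^1}$$
is continuous in $s$. It tends to $0$ along the family of part 2. Along the family of part 3 its lower limit is some $r_0>0$, because all limits of that family are broken at time $T$.

For small $\epsilon$ we can therefore choose $s_\epsilon$ between the two families with $\phi_\epsilon(s_\epsilon)=\frac{r_0}4(2+\sin\frac1\epsilon)$. Then $s_\epsilon\to s_*$. For every $r\in[\frac{r_0}4,\frac{3r_0}4]$ this family has a limit with $2\|\chi(T)-\chi_{\bar h(T)}\|_{L^1}=r$. The proof of Theorem 1.1 is complete. ∎

**Remark 3.9.** Extending the solutions constantly in further variables gives the same non-uniqueness on $\mathbb T^3$ and in all higher dimensions. The data are even in both variables, so for $\nu=\infty$ the solutions also solve the Cahn–Hilliard equation in $(0,\pi)^2$ with Neumann conditions for $c^\epsilon$ and $\mu^\epsilon$.

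The non-uniqueness is proved at one value of the parameter $s$, not for an open set of interfaces. The proof gives no rate for $s_\epsilon-s_*$, and it does not decide whether the particular family $s_\epsilon\equiv s_*$ converges after $t_*$.
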